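# Finding Ground-State Energies of Gapped Spin Chains via Sums of Squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the standard semidefinite lower bounds on the ground-state energy per site of a translation-invariant quantum spin chain. The general error bound at level $\ell$ is $O(1/\ell)$, and exponential convergence has been expected for gapped systems. We prove exponential convergence for every finite-range chain whose energy density is minimized by finitely many phases, each with a spectral gap. There is no small parameter, and the phases may break symmetries or coexist at a first-order transition. Precision $\varepsilon$ is therefore certified by a semidefinite program of size polynomial in $1/\varepsilon$. The optimal marginals also converge exponentially, and the rate is optimal up to the constant in the exponent. Following an idea of Rudi, Marteau-Ferey and Bach for smooth functions, we first establish an exact sum-of-squares representation in an infinite-dimensional algebra. This representation also shows that every such chain is frustration-free, with exponentially decaying terms.

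## 1 Introduction

Let $h$ be a self-adjoint operator on finitely many consecutive sites of an infinite chain of $d$-level spins. Let $\tau$ be the shift, and let $H=\sum_{z\in\mathbb Z}\tau_zh$ be the formal Hamiltonian. The problem is to compute

$$e_*=\min\{\rho(h):\ \rho\text{ a translation-invariant state}\}.\tag{1}$$

Trial states give upper bounds. The standard lower bound keeps only a density matrix on $\ell$ consecutive sites:

$$e_\ell=\min\operatorname{Tr}(\sigma h)\quad\text{such that}\quad\sigma\succeq0,\quad\operatorname{Tr}\sigma=1,\quad\operatorname{Tr}_1\sigma=\operatorname{Tr}_\ell\sigma.\tag{2}$$

Here $\operatorname{Tr}_1$ and $\operatorname{Tr}_\ell$ trace out the first and the last site. This is a semidefinite program of size $d^\ell$. An argument going back to Anderson gives $e_*-e_\ell=O(1/\ell)$ [2, 3, 4], so the guaranteed cost of precision $\varepsilon$ is exponential in $1/\varepsilon$.

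For gapped chains, relaxations of this kind are expected to converge exponentially (see, e.g., [5]). Rates that do not use a gap have been proved for sum-of-squares hierarchies on finitely many qubits [6, 7]. Hastings [8] relates such hierarchies to perturbation theory, and convergence guarantees for local relaxations are the subject of the recent paper [9]. To our knowledge, all fast rates obtained so far need extra structure, such as commuting terms, free fermions or weak coupling. Energy densities of gapped chains can be approximated efficiently with matrix product states [10], but this does not bound the error of Eq. (2).

A related question is whether a gapped Hamiltonian can be rewritten as a sum of *positive* quasi-local terms that annihilate the ground state. Kitaev [11, App. D] and Hastings [12] construct quasi-local terms that annihilate it, exactly or approximately. Sengoku, Po and Watanabe [13] observe that Kitaev's terms need not be positive. They obtain positive, exponentially decaying terms for free fermions, and point out that the general argument does not provide them.

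In this paper we settle both questions for chains with finitely many gapped phases.

## 2 Outline of contributions

Rudi, Marteau-Ferey and Bach [1] consider a smooth function $f$ with finitely many minimizers, each with a positive definite Hessian. They prove that $f-f_*$ is *exactly* a sum of squares in a function algebra closed under smooth functional calculus. The regularity of the squares then gives a fast rate for a finite semidefinite program. We carry this idea over to Eq. (1). Exponential localization replaces smoothness, and the spectral gap replaces the Hessian condition.

**Tight relaxation.** Let $\mathcal E$ be the algebra of exponentially localized observables, defined in Sec. 3. The infinite-dimensional problem is

$$\max e\quad\text{such that}\quad h-e=w^2+b-\tau b,\qquad w,b\in\mathcal E\text{ self-adjoint}.\tag{3}$$

Every feasible $e$ is at most $e_*$. We show that $e_*$ is feasible, and then truncate $w$ and $b$ to obtain a certificate for Eq. (2).

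**Theoretical guarantees.** We work under the following assumption.

**Assumption 1 (Finitely many gapped phases).**

(a) There are distinct states $\omega_1,\dots,\omega_q$, permuted by $\tau$, whose translation-invariant convex combinations are exactly the minimizers of Eq. (1).

(b) There is $\gamma>0$ such that, for every $i$ and every local $A$,
$$\omega_i(A^*[H,A])\ge\gamma\big(\omega_i(A^*A)-|\omega_i(A)|^2\big).$$

Every chain with a unique gapped ground state satisfies this with $q=1$. Larger $q$ allows for broken discrete symmetries, dimerization and first-order coexistence.

**Theorem 1 (Main result).** *Under Assumption 1 there are $C,c>0$, depending only on $h$, such that the following hold.*

1. *Problem (3) has a solution with $e=e_*$.*
2. *For all $\ell$ for which Eq. (2) is defined, $0\le e_*-e_\ell\le Ce^{-c\ell}$.*
3. *If $\sigma$ solves Eq. (2), its marginal on the central $2\lfloor(\ell-2)/8\rfloor+1$ sites is within $Ce^{-c\ell}$, in trace norm, of the marginal of a convex combination of the $\omega_i$.*

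For fixed $h$, a program of size $d^\ell=\varepsilon^{-O(1)}$ thus certifies precision $\varepsilon$.

**Remark 1 (Optimality).** There are gapped chains for which the error decays no faster than exponentially, and gapless chains for which it is at least of order $\ell^{-2}$ (Proposition 2).

**Relationship to earlier techniques.** Gaussian filters and local approximations of the ground-state projector are due to Hastings [12, 18]. Adding a second copy in order to cut a state is familiar from the theory of invertible phases [19]; see also [17]. Lemma 1 is akin to the relative bounds used for frustration-free Hamiltonians [20], and Lemma 5 imitates the proof of Kadison's transitivity theorem. The commutative counterpart of Eq. (3) is Mañé's lemma in ergodic optimization [21].

**Organization of the paper.** Sec. 3 fixes the setting and Sec. 4 proves that Eq. (3) is tight. Sec. 5 derives the rate, Sec. 6 treats the marginals, and Sec. 7 discusses the results. Appendix A constructs three localized operators used throughout.

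## 3 Setting

### 3.1 Definitions and notation

Let $\mathfrak A$ be the quasi-local $C^*$-algebra of the chain, $\mathfrak A_X$ the subalgebra of $X\subset\mathbb Z$, and $\mathfrak A_r=\mathfrak A_{[-r,r]}$. For a positive functional $\varphi$, put $\|A\|_\varphi=\varphi(A^*A)^{1/2}$. The positive constants $C,c$ may change from line to line. We write $a_r\approx a_r'$ when $\|a_r-a_r'\|\le Ce^{-cr}$.

**Localized observables.** Let $\mathbb E_r$ be the normalized partial trace onto $\mathfrak A_r$, and let $t_r(A)=\|A-\mathbb E_rA\|$. Note that $t_r(A)\le2\operatorname{dist}(A,\mathfrak A_r)$. We call $A$ *localized at $x$*, with constants $(C,c)$, if
$$\|A\|\le C\qquad\text{and}\qquad t_r(\tau_{-x}A)\le Ce^{-cr}\quad\text{for all }r.$$

These observables form a $\tau$-invariant $*$-algebra $\mathcal E$. It is closed under smooth functions of self-adjoint elements, because such functions are operator Lipschitz on bounded sets. It is closed under square roots of positive elements, because $\|A^{1/2}-B^{1/2}\|\le\|A-B\|^{1/2}$. In each case the new constants depend only on the old ones.

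We write $k\sim k'$ if $k-k'=b-\tau b$ for a self-adjoint $b\in\mathcal E$. Then $k$ and $k'$ have the same expectation in every translation-invariant state. They also define the same derivation $\delta_k=\sum_z[\tau_zk,\cdot\,]$ on local observables.

**Phases.** Let $(\mathcal H_i,\pi_i,\Omega_i)$ be the GNS triple of $\omega_i$; we usually omit $\pi_i$. Put $\Omega=\bigoplus_i\Omega_i$, and fix $N\ge1$ with $\omega_i\circ\tau_N=\omega_i$ for all $i$. The analogue of the functions vanishing to second order at the minimizers is the real vector space
$$\mathcal J=\{X\in\mathcal E:\ X=X^*,\ X\Omega=0\}.$$
It is invariant under $\tau$ and under $X\mapsto|X|$. For $k\in\mathcal J$ we write $k_z=\tau_zk$. We say that $k$ *has gap $g\ge0$* if Assumption 1(b) holds with $\delta_k$ and $g$ in place of $[H,\cdot\,]$ and $\gamma$.

### 3.2 Results used from the literature

**(F1)** *Lieb–Robinson bound* [15]. The dynamics $\alpha_t$ of a bounded finite-range interaction satisfies $t_r(\alpha_tA)\le C_Ae^{v|t|-r}$ for some $v>0$ and every local $A$.

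**(F2)** *Ground states* [14, Thms. 6.2.4, 6.2.58, 5.3.37]. A self-adjoint $k\in\mathcal E$ defines an interaction $\Phi$ on intervals with $\sum_{X\ni0}e^{\lambda|X|}\|\Phi(X)\|<\infty$ for some $\lambda>0$. Local observables are then analytic for $\delta_k$. A state $\rho$ that minimizes $\rho(k)$ among translation-invariant states is a ground state, meaning that $\rho(A^*\delta_kA)\ge0$ for local $A$. So is every state in a finite convex decomposition of $\rho$.

**(F3)** *Split property* [16, Cor. 1.6]; see also [17, Cor. 4.7]. A state $\omega_i$ satisfying Assumption 1(b) is pure. Its GNS Hamiltonian $H_i$ has kernel $\mathbb C\Omega_i$ and no other spectrum below $\gamma$. For each $x$, the representation $\pi_i$ is a tensor product of irreducible representations of $\mathfrak A_{(-\infty,x]}$ and $\mathfrak A_{(x,\infty)}$.

### 3.3 Two copies of the chain

We use the same notation on the doubled chain $\mathfrak B=\mathfrak A\otimes\mathfrak A$. Let $\mathsf s_x$ be the automorphism that exchanges the two copies on the sites $z>x$. Let $S_{(x,y]}\in\mathfrak B$ be the unitary that exchanges them on $(x,y]$.

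By (F3), $\mathsf s_x$ is implemented on $\mathcal H_i\otimes\mathcal H_i$ by exchanging the two right-hand tensor factors. Let $\Theta_{i,x}$ be the image of $\Psi_i=\Omega_i\otimes\Omega_i$ under this exchange. Then $S_{(x,y]}\Theta_{i,x}=\Theta_{i,y}$.

**Proposition 1 (Exact localized operators).** *There exist:*

*(a) $M_1,\dots,M_q\in\mathcal E$ with $M_i\ge0$, $\sum_iM_i^2=1$ and $M_i\Omega_j=\delta_{ij}\Omega_j$;*

*(b) a localized contraction $V\in\mathfrak B$ with $V\Psi_i=\Theta_{i,0}$ and $V^*\Theta_{i,0}=\Psi_i$ for all $i$;*

*(c) an element $k^h\in\mathcal J$ with $k^h\sim h-e_*$. In particular, $k^h$ has gap $\gamma$.*

The proof is in Appendix A. The $M_i$ play the role of the partition of unity by squares in [1].

Put $V_x=\tau_xV$ and $W_x=(1-V_x^*V_x)^{1/2}$. Put $M_{i,x}=\tau_xM_l$, where $\omega_l=\omega_i\circ\tau_x$. Since $\tau$ permutes the phases,
$$V_x\Psi_i=\Theta_{i,x},\qquad V_x^*\Theta_{i,x}=\Psi_i,\qquad W_x\Psi_i=0,\qquad M_{i,x}\Omega_j=\delta_{ij}\Omega_j.$$

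## 4 Tightness of the infinite-dimensional problem

The operator $k^h$ annihilates the phases but need not be positive. In Lemma 1 we construct a defect operator $n$ that plays the role of the squared distance to the minimizers. In Lemmas 2 and 3 we bound the energy of a window from below, up to defects at its two ends. Lemma 4 deduces that the energy density controls the defect density. In Theorem 2 we average over windows, so that the bulk absorbs the boundary terms.

### 4.1 A local distance to the minimizers

**Lemma 1 (Defect operator).** *There is a positive $n\in\mathcal J$ such that every $X\in\mathcal J$ localized at $x$ satisfies*
$$\pm X\le C\sum_ze^{-c|z-x|}n_z.$$
*The constants $C,c$ depend on $X$ only through its localization constants.*

*Proof.* **Step 1. Exchanging an interval.** Define the contraction $T_r=V_{2r}^*S_{(-2r,2r]}V_{-2r}$. It fixes every $\Psi_i$. Since $V$ is localized,
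$$\|(A\otimes1)T_r-T_r(1\otimes A)\|\le Ce^{-cr}\|A\|,\qquad A\in\mathfrak A_r.\tag{4}$$
The operator $G_z=S_{(z,z+1]}V_z-V_{z+1}$ annihilates every $\Psi_i$, and telescoping gives
$$T_r-1=\sum_{z=-2r}^{2r-1}V_{2r}^*S_{(z+1,2r]}G_z-W_{2r}^2.\tag{5}$$

**Step 2. Definition of $n$.** Set
$$D_{i,z}=\big((\mathrm{id}\otimes\omega_i)(G_z^*G_z+W_z^4)\big)^{1/2},\qquad n_z=\sum_i\Big(M_{i,z}D_{i,z}^2M_{i,z}+(M_{i,z}-M_{i,z+1})^2\Big).$$
We have $D_{i,z}\Omega_i=0$, so $n_z\in\mathcal J$. Translation only relabels the summands, so $n_z=\tau_zn_0$. We take $n=n_0$.

Let $\rho$ be any state and let $|u|\le2r$. Use Eq. (5), and then move $M_{i,u}$ to $M_{i,z}$ one site at a time. This gives
$$\|(T_r-1)(M_{i,u}\otimes1)\|_{\rho\otimes\omega_i}\le\sum_{|z|\le2r}\|D_{i,z}M_{i,u}\|_\rho\le Cr\sum_{|z|\le2r}\rho(n_z)^{1/2}.\tag{6}$$

**Step 3. Expansion over scales.** Fix $i$ and put $P_r=(\mathrm{id}\otimes\omega_i)(T_r)$. This contraction fixes $\Omega_i$. By the Kadison–Schwarz inequality, Eq. (6) also bounds $\|(1-P_r)M_i\|_\rho$. Applying Eq. (4) to $\mathbb E_rA$ gives
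$$\|AP_r\|\le2t_r(A)+Ce^{-cr}\|A\|\qquad\text{whenever }A\Omega_i=0.\tag{7}$$

We may assume $x=0$. Let $r_m=4^m$, $A_0=|X|^{1/2}M_i$ and $A_{m+1}=A_mP_{r_m}$. Every $A_m$ annihilates $\Omega_i$. Each factor of $A_m$ is within $Ce^{-cr_m}$ of $\mathfrak A_{r_m}$, so $t_{r_m}(A_m)\le C(m+1)e^{-cr_m}$. Eq. (7) then gives $\|A_m\|\le Ce^{-cr_m}$, after changing constants.

Hence $A_0=\sum_mA_m(1-P_{r_m})$, and
$$\big\||X|^{1/2}M_i^2\big\|_\rho\le C\sum_mr_me^{-cr_m}\sum_{|z|\le2r_m}\rho(n_z)^{1/2}\le C\sum_ze^{-c|z|}\rho(n_z)^{1/2}.$$
Summing over $i$ and using Cauchy–Schwarz, we get $\rho(|X|)\le C\sum_ze^{-c|z|}\rho(n_z)$ for every state $\rho$. ∎

### 4.2 Gluing states

Define the unital completely positive map $\Gamma_x:\mathfrak A\to\mathfrak B$ by
$$\Gamma_xA=V_x^*\,\mathsf s_x(A\otimes1)\,V_x+W_x\,\mathsf s_x(A\otimes1)\,W_x.$$
Since $V$ and $W_0$ are localized, for $\|A\|\le1$ we have
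$$\Gamma_0A\approx A\otimes1\ \text{ on }\mathfrak A_{(-\infty,-r)},\qquad\Gamma_0A\approx1\otimes A\ \text{ on }\mathfrak A_{(r,\infty)},\qquad t_r(\Gamma_0A)\approx0\ \text{ on }\mathfrak A_r.\tag{8}$$

For positive functionals put $\varphi\#_x\psi=(\varphi\otimes\psi)\circ\Gamma_x$. This joins the left part of $\varphi$ to the right part of $\psi$. Proposition 1(b) gives $\omega_j\#_x\omega_j=\omega_j$.

A positive functional $\varphi$ has *right end $j$* if, with constants that may depend on $\varphi$,
$$\|A\|_\varphi\le C\|A\|_{\omega_j}+Ce^{-cr}\|A\|\qquad\text{for all }r\ge1,\ A\in\mathfrak A_{(r,\infty)}.\tag{9}$$
Left ends are defined symmetrically. A *kink of type $(i,j)$* is a positive functional with left end $i$ and right end $j$; we allow $i=j$. We use three properties and their mirror images.

- If $\psi$ has right end $j$, then so does $\psi(B^*\cdot B)$ for $B\in\mathcal E$, because $B$ almost commutes with $\mathfrak A_{(r,\infty)}$. So does $\varphi\#_x\psi$ for any $\varphi$, by Eq. (8).
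- If $\varphi$ has right end $j$, then $\varphi\circ\tau_{mN}\to\varphi(1)\omega_j$ weakly as $m\to\infty$. Indeed, every limit point is dominated by a multiple of the pure state $\omega_j$.
- If $\varphi$ is a kink and $k\in\mathcal J$, then $\|k_z\|_\varphi\le Ce^{-c|z|}$. So the total energy $\operatorname{En}_k(\varphi)=\sum_z\varphi(k_z)$ is well defined.

The gap directly controls only kinks with equal ends. The next lemma handles the others by shifting energy between them.

**Lemma 2 (Energy of kinks).** *Let $k\in\mathcal J$ have gap $g\ge0$. There is $k'\in\mathcal J$ with $k'\sim k$ such that*
$$\operatorname{En}_{k'}(\varphi)\ge\frac gq\,\varphi(X)$$
*for every kink $\varphi$ and every $X\in\mathcal J$ with $0\le X\le1$.*

*Proof.* **Step 1.** *If $\varphi$ has type $(i,i)$, $0\le X\le1$ and $X\Omega_i=0$, then $\operatorname{En}_k(\varphi)\ge g\varphi(X)$.*

Write $\pi_i=\pi^L\otimes\pi^R$ as in (F3), with the cut at $0$. Split the restriction of $\varphi$ to the right half-chain into a $\pi^R$-normal part and a part $\varphi_s$ disjoint from $\pi^R$.

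Removing finitely many sites preserves disjointness. So $\mathfrak A_{(r,\infty)}$ contains contractions $A$ with $\|A\|_{\omega_i}$ arbitrarily small and $\|A\|_{\varphi_s}^2$ arbitrarily close to $\varphi_s(1)$. Letting $r\to\infty$ in Eq. (9) gives $\varphi_s=0$. The same holds on the left. The GNS representation of $\varphi$ therefore restricts to multiples of the irreducible representations $\pi^L$ and $\pi^R$, so it is a multiple of $\pi_i$. Thus $\varphi$ is given by a vector $\xi\in\mathcal H_i\otimes\ell^2$.

For local $A$ define $KA\Omega_i=(\delta_kA)\Omega_i=\sum_zk_zA\Omega_i$. By (F2) and Nelson's analytic vector theorem, $K$ is essentially self-adjoint. Its closure satisfies $K\ge g(1-|\Omega_i\rangle\langle\Omega_i|)\ge gX$.

Since $\sum_z\|k_z\xi\|<\infty$, testing against the core shows that $\xi$ is in the domain of $K\otimes1$ and that $(K\otimes1)\xi=\sum_zk_z\xi$. The claim follows.

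**Step 2.** *Energies add under gluing.*

Let $\varphi,\psi$ be states of types $(i,j)$ and $(j,l)$. Put $\varphi^m=\varphi\circ\tau_{mN}$ and $\psi^m=\psi\circ\tau_{-mN}$. Both tend weakly to $\omega_j$. So the state $\chi^m=\varphi^m\#_0\psi^m$, which has type $(i,l)$, also tends weakly to $\omega_j$.

By Eq. (8), the series
$$B=\sum_{z\le0}(\Gamma_0k_z-k_z\otimes1)+\sum_{z>0}(\Gamma_0k_z-1\otimes k_z)$$
converges in norm, and $(\omega_j\otimes\omega_j)(B)=0$. Hence
$$\operatorname{En}_k(\chi^m)=\sum_{z\le0}\varphi^m(k_z)+\sum_{z>0}\psi^m(k_z)+(\varphi^m\otimes\psi^m)(B)\longrightarrow\operatorname{En}_k(\varphi)+\operatorname{En}_k(\psi).$$

**Step 3.** *Every cycle of kinks costs at least $g$.*

Take states of types $(i_0,i_1),\dots,(i_{s-1},i_0)$, where $s\ge2$ and $i_0,\dots,i_{s-1}$ are distinct. Glue them successively as in Step 2. The last gluing takes place in the phase $j=i_{s-1}\ne i_0$, so it gives states of type $(i_0,i_0)$ with $\chi^m(M_j^2)\to1$. Step 1 with $X=M_j^2$ shows that the $s$ energies sum to at least $g$.

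For $i\ne j$, let $m_{ij}$ be the infimum of $\operatorname{En}_k$ over states of type $(i,j)$. Such states exist, for example $\omega_i\#_0\omega_j$. The case $s=2$ shows that $m_{ij}>-\infty$. A simple cycle has at most $q$ edges, so the weights $m_{ij}-g/q$ have no negative cycle.

**Step 4.** *Shifting the energy.*

By Step 3, shortest-path potentials give real numbers $a_i$ with
$$m_{ij}+a_i-a_j\ge g/q\qquad(i\ne j).$$
The $m_{ij}$ are invariant under the permutation induced by $\tau$. After averaging, we may assume that the $a_i$ are invariant too.

Put $b=\sum_ia_iM_i^2$ and $k'=k+b-\tau b$. Both $b$ and $\tau b$ act on $\Omega_j$ as multiplication by $a_j$, so $k'\in\mathcal J$. For a kink of type $(i,j)$, telescoping gives
$$\operatorname{En}_{k'}(\varphi)=\operatorname{En}_k(\varphi)+\varphi(1)(a_i-a_j).$$
For $i\ne j$ this is at least $\varphi(1)g/q\ge\varphi(X)g/q$. For $i=j$, Step 1 applies. ∎

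### 4.3 From windows to a sum of squares

The following maps measure the phase near a site and continue the state with that phase on one side:
$$L_yA=\sum_jM_{j,y}\,(\mathrm{id}\otimes\omega_j)(\Gamma_yA)\,M_{j,y},\qquad R_xA=\sum_iM_{i,x}\,(\omega_i\otimes\mathrm{id})(\Gamma_xA)\,M_{i,x}.$$
The map $L_y$ keeps the part to the left of $y$, and $R_x$ keeps the part to the right of $x$. Both are unital and completely positive, and both preserve $\mathcal E$ and every $\omega_j$. By the Kadison–Schwarz inequality they preserve $\mathcal J$.

**Lemma 3 (Window inequality).** *Let $k,g,k'$ be as in Lemma 2. There are $C_0,c_0>0$ such that, with $\tilde n_x=\sum_ze^{-c_0|z-x|}n_z$,*
$$\sum_{x<z\le y}k'_z+C_0(\tilde n_x+\tilde n_y)\ \ge\ \frac gq\,L_yR_xX\tag{10}$$
*for all $x<y$ and all $X\in\mathcal J$ with $0\le X\le1$.*

*Proof.* **Step 1.** *If $Y\in\mathcal J$ is localized at $z$, then*
$$L_yY=\mathbf 1_{z\le y}Y+e^{-c|z-y|}Y',\qquad R_xY=\mathbf 1_{z>x}Y+e^{-c|z-x|}Y'',\tag{11}$$
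*where $Y',Y''\in\mathcal J$ are localized at $y$ and $x$ respectively. All constants depend only on those of $Y$.*

By translation and symmetry it suffices to treat $L_0$. Let $Z=L_0Y-\mathbf 1_{z\le0}Y$. Approximate $Y$ by an observable supported within distance $|z|/2$ of $z$. Eq. (8) and $\omega_j(Y)=0$ give $\|Z\|\le Ce^{-c|z|}$.

For $r\ge2|z|$, the last part of Eq. (8) gives $t_r(Z)\le Ce^{-cr}$. For $r<2|z|$ we use $t_r(Z)\le2\|Z\|$. Hence $t_r(Z)\le Ce^{-c(r+|z|)}$ for all $r$, which proves the claim.

**Step 2.** *Conclusion.*

Apply Eq. (11) twice to each $k'_z$ and sum. We obtain the norm-convergent identity
$$\sum_zL_yR_xk'_z=\sum_{x<z\le y}k'_z+B+B',$$
where $B,B'\in\mathcal J$ are localized at $x$ and $y$, with constants independent of $x,y$. Lemma 1 gives $B+B'\le C_0(\tilde n_x+\tilde n_y)$.

For any state $\rho$, put $\varphi_j=\rho(M_{j,y}\cdot M_{j,y})\#_y\omega_j$. Then
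$$\rho\circ L_yR_x=\sum_{i,j}\omega_i\#_x\varphi_j(M_{i,x}\cdot M_{i,x})$$
is a sum of kinks. Lemma 2 gives $\sum_z\rho(L_yR_xk'_z)\ge(g/q)\rho(L_yR_xX)$. Since $\rho$ is arbitrary, Eq. (10) follows. ∎

We now use, for the first time, that there are no other minimizers.

**Lemma 4 (Quadratic growth).** *There is $\eta>0$ such that $\rho(k^h)\ge\eta\,\rho(n)$ for every translation-invariant state $\rho$.*

*Proof.* Suppose not. Then there are invariant states $\rho_m$ with $0\le\rho_m(k^h)<\rho_m(n)/m$. Along a free ultrafilter, define
$$\phi(X)=\lim_m\frac{\rho_m(X)}{\rho_m(n)},\qquad X\in\mathcal J.$$
The limit is finite by Lemma 1. The functional $\phi$ is linear, positive and $\tau$-invariant, with $\phi(n)=1$ and $\phi(k^h)=0$.

**Step 1.** *$\phi$ is bounded in operator norm.*

Let $X\in\mathcal J$ with $0\le X\le1$. By Eq. (11) and Lemma 1,
$$|\rho_m(L_rR_{-r}X-X)|\le C_Xe^{-c_Xr}\rho_m(n).$$
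Apply Lemma 3 with $k=k^h$, $g=\gamma$ and $(x,y)=(-r,r)$. This gives
$$\frac\gamma q\,\rho_m(X)\le2r\,\rho_m(k^h)+\big(C+C_Xe^{-c_Xr}\big)\rho_m(n),$$
where $C$ is independent of $X$, $r$ and $m$. Divide by $\rho_m(n)$, take the limit in $m$, and then let $r\to\infty$. We find $\phi(X)\le C_1:=Cq/\gamma$.

The positive part $X_+$ of any $X\in\mathcal J$ lies in $\mathcal J$. So $\phi(X)\le C_1\|X_+\|$ on all of $\mathcal J$.

**Step 2.** *$\phi$ produces another minimizer.*

The function $Y\mapsto C_1\|Y_+\|$ is sublinear on the self-adjoint part of $\mathfrak A$. By Hahn–Banach, $\phi$ has an extension dominated by it, and any such extension is positive. Averaging over translations gives an invariant positive extension $\bar\phi$.

Since $\bar\phi(n)=1$, it is nonzero. Since $\bar\phi(k^h)=0$, its normalization minimizes Eq. (1). Assumption 1(a) then forces $\bar\phi(n)=0$, a contradiction. ∎

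**Theorem 2 (Exact sum of squares).** *There are self-adjoint $w,b\in\mathcal E$ and $\eta'>0$ such that*
$$h-e_*=w^2+b-\tau b,\qquad w\Omega=0,\qquad w^2\ge\eta'n.$$

*Proof.* **Step 1. Setting aside part of the energy.** By Lemma 4, the state $q^{-1}\sum_i\omega_i$ minimizes the expectation of $k=k^h-\eta n$ among invariant states. By (F2), each $\omega_i$ is a ground state for $k$. In other words, $k$ has gap $0$. Lemma 3 gives $k'\sim k$ with
$$\sum_{|z|\le r}k'_z+C_0(\tilde n_{-r-1}+\tilde n_r)\ge0\qquad(r\ge0).$$

**Step 2. Averaging over windows.** Let $e^{-c_0/2}\le\theta<1$. Then
$$\sum_{r\ge0}\theta^r\big(e^{-c_0|z-r|}+e^{-c_0|z+r+1|}\big)\le C_2\theta^{|z|},$$
with $C_2$ independent of $\theta$ and $z$. Multiply the inequality of Step 1 by $(1-\theta)\theta^r$ and sum over $r$:
$$\sum_z\theta^{|z|}k'_z+C_0C_2(1-\theta)\sum_z\theta^{|z|}n_z\ge0.$$
Choose $\theta$ so that $C_0C_2(1-\theta)\le\eta/2$. With $Z=\sum_z\theta^{|z|}$, we obtain
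$$p:=\frac1Z\sum_z\theta^{|z|}\tau_z(k'+\eta n)\ \ge\ \frac\eta{2Z}\,n\ \ge\ 0,\qquad p\in\mathcal J.$$

**Step 3. Taking the square root.** For self-adjoint $Y\in\mathcal E$, telescoping gives
$$Y-\frac1Z\sum_z\theta^{|z|}\tau_zY=(1-\tau)\sum_uc_u\tau_uY,$$
with real coefficients $|c_u|\le C\theta^{|u|}$. Hence $p\sim k'+\eta n\sim k^h\sim h-e_*$. Take $w=p^{1/2}\in\mathcal E$. ∎

This proves Theorem 1(1).

## 5 Convergence of the finite-dimensional problem

**Proof of Theorem 1(2).** The marginal of a minimizer of Eq. (1) is feasible for Eq. (2), so $e_\ell\le e_*$.

Let $r=\lfloor(\ell-2)/2\rfloor$ and place the window so that it contains $[-r,r+1]$. After adjusting $C$, we may assume $h\in\mathfrak A_r$. Theorem 2 gives
$$h-e_*\approx(\mathbb E_rw)^2+\mathbb E_rb-\tau\mathbb E_rb.$$
For feasible $\sigma$, the square has nonnegative expectation. The last two terms have equal expectations, because $\operatorname{Tr}_1\sigma=\operatorname{Tr}_\ell\sigma$. Hence $\operatorname{Tr}(\sigma h)\ge e_*-Ce^{-cr}$. ∎

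For the lower bound we use the Ising chain $h=-\lambda\sigma^x_0\sigma^x_1-\sigma^z_0$. It has a unique gapped ground state when $0<\lambda<1$, and it is gapless at $\lambda=1$ [22, 23].

**Proposition 2 (Lower bounds).** *For large $\ell$, this chain satisfies $e_*-e_\ell\ge c\lambda^\ell\ell^{-3/2}$ if $0<\lambda<1$, and $e_*-e_\ell\ge c\ell^{-2}$ if $\lambda=1$.*

*Proof.* A cyclically invariant ground state of the ring of length $\ell$ is feasible for Eq. (2). With $f(t)=|1-\lambda e^{it}|$, the exact solution [22] gives
$$e_\ell\le-\frac1\ell\sum_{m=0}^{\ell-1}f\Big(\frac{(2m+1)\pi}\ell\Big),\qquad e_*=-\hat f(0).$$

For $\lambda=1$, the upper bound equals $-2/(\ell\sin\frac\pi{2\ell})=e_*-\frac\pi{6\ell^2}+O(\ell^{-4})$.

For $\lambda<1$, it equals $e_*+2\hat f(\ell)+O(\lambda^{2\ell})$. Write $\sqrt{1-z}=1-\sum_{m\ge1}s_mz^m$, where $s_m$ is positive, decreasing and of order $m^{-3/2}$. Then
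$$\hat f(\ell)=\lambda^\ell\Big(-s_\ell+\sum_{m\ge1}s_ms_{m+\ell}\lambda^{2m}\Big)\le-\lambda^\ell s_\ell\sqrt{1-\lambda^2}.\qquad∎$$

## 6 Recovering the minimizers

The inequality $w^2\ge\eta'n$ shows that an optimal $\sigma$ has almost no defects.

**Proof of Theorem 1(3).** Let $r=\lfloor(\ell-2)/8\rfloor$, which we may assume large. Center the window so that it contains $[-4r,4r+1]$, and extend $\sigma$ to a state $\rho$ of $\mathfrak A$.

For $|z|\le2r$, the constraints give $\rho(\tau_zh)=e_\ell\le e_*$ and $\rho(\tau_zb-\tau_{z+1}b)\approx0$. Theorem 2 then gives $\rho(n_z)\approx0$.

Let $\xi_i$ be the GNS vector of $\rho(M_{i,2r}\cdot M_{i,2r})\otimes\omega_i$. By Eq. (6), $T_r\xi_i\approx\xi_i$. Since $T_r$ is a contraction, $\|T_r^*\xi_i-\xi_i\|^2\le2\|T_r\xi_i-\xi_i\|$, so also $T_r^*\xi_i\approx\xi_i$.

For $A\in\mathfrak A_r$ with $\|A\|\le1$, Eq. (4) now gives
$$\rho(M_{i,2r}AM_{i,2r})\approx\langle\xi_i,(A\otimes1)T_r\xi_i\rangle\approx\langle T_r^*\xi_i,(1\otimes A)\xi_i\rangle\approx\rho(M_{i,2r}^2)\,\omega_i(A).$$
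Finally, $[A,M_{i,2r}]\approx0$ and $\sum_iM_{i,2r}^2=1$. Summing over $i$ yields $\rho(A)\approx\sum_i\rho(M_{i,2r}^2)\,\omega_i(A)$, uniformly in $A$. ∎

## 7 Discussion

**Frustration-free form.** By Theorem 2, $H$ and $\sum_z\tau_z(w^2)$ generate the same dynamics. Each term $\tau_z(w^2)$ is positive, has exponential tails and annihilates every $\Omega_i$. Under Assumption 1, this supplies the positivity that [13] found missing from the construction in [11].

**Other hierarchies.** The certificate in Sec. 5 uses only positive operators on $\ell$ consecutive sites and translation invariance. The same bound on the energy error therefore holds for every stronger relaxation.

**Limitations.** Lemma 4 uses compactness, so the constants $C,c$ are not explicit. The proof is one-dimensional, since it uses the split property and the fact that a window has only two boundary points. We do not treat higher dimensions or infinitely many minimizing phases.

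## A Construction of the localized operators

We first build strictly local operators that have the required properties up to exponentially small errors. We then correct them.

### A.1 Correcting approximate identities

A vector $\Psi$ in a representation of $\mathfrak A$ *admits local projectors* if there are uniformly bounded $\Pi_r\in\mathfrak A_{4r}$, $r\ge1$, such that
$$\Pi_r\Psi\approx\Psi,\qquad\|A\Pi_r\|\le C\|A\Psi\|\quad\text{for all }A\in\mathfrak A_r.$$
The $\Pi_r$ need not be self-adjoint or idempotent.

**Lemma 5 (Correction).** *Let $\Psi,\Psi'$ admit local projectors. Suppose that $b_r\in\mathfrak A_r$ satisfy $\|b_r\|\le Cr$, $b_r\Psi\approx\xi$ and $b_r^*\Psi'\approx\xi'$. Then some $b\in\mathcal E$ satisfies $b\Psi=\xi$ and $b^*\Psi'=\xi'$. If $\Psi=\Psi'$ and $\xi=\xi'$, then $b$ can be chosen self-adjoint.*

*Proof.* Let $r_m=4^m$ and $B_0=0$. Define
$$X_m=B_m-b_{r_m},\qquad B_{m+1}=b_{r_m}+(1-\Pi'_{r_m})^*X_m(1-\Pi_{r_m}).$$
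By induction, $B_m,X_m\in\mathfrak A_{r_m}$ and $\|X_m\|\le C^{m+1}$. This growth is polynomial in $r_m$, so
$$\|B_{m+1}\Psi-\xi\|+\|B_{m+1}^*\Psi'-\xi'\|\le Ce^{-cr_m}.$$
Consequently $\|X_m\Psi\|+\|X_m^*\Psi'\|\le Ce^{-cr_m}$. The difference
$$B_{m+1}-B_m=-X_m\Pi_{r_m}-(X_m^*\Pi'_{r_m})^*(1-\Pi_{r_m})$$
therefore has norm at most $Ce^{-cr_m}$. So $b=\lim B_m$ lies in $\mathcal E$ and satisfies both identities. For the last claim, replace $b$ by $(b+b^*)/2$. ∎

### A.2 Proof of Proposition 1

Let $\nu_r(t)=(2\pi r)^{-1/2}e^{-t^2/2r}$, so that $\int\nu_r(t)e^{itE}dt=e^{-rE^2/2}$. Suppose that a continuous family $A(t)$ satisfies $\|A(t)\|\le C(1+|t|)$ and $t_r(A(t))\le Ce^{v|t|-r}$. Splitting the integral at $|t|=r/2v$ shows that
$$\langle A\rangle_r:=\mathbb E_r\int\nu_r(t)A(t)\,dt\ \approx\ \int\nu_r(t)A(t)\,dt.\tag{12}$$

**Step 1. Approximate phase detectors.** Choose a local self-adjoint $A$ for which the numbers $\mu_j=\omega_j(A)$ are distinct, and let $F_r=\langle\alpha_tA\rangle_r$. By (F1), Eq. (12) and the gap, $F_r\Omega_j\approx\mu_j\Omega_j$.

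Choose smooth functions $f_i\ge0$ with $\sum_if_i^2=1$ and $f_i(\mu_j)=\delta_{ij}$. Then $Q_{i,r}=f_i(F_r)\in\mathfrak A_r$ satisfies $Q_{i,r}\Omega_j\approx\delta_{ij}\Omega_j$.

**Step 2. Approximate exchange.** Put $h^{(2)}=h\otimes1+1\otimes h$ and
$$Y=\sum_z\big(\mathsf s_0\tau_zh^{(2)}-\tau_zh^{(2)}\big).$$
Only terms crossing the cut contribute, so $Y$ is local. Also $\mathsf s_0Y=-Y$.

On $\mathcal H_i\otimes\mathcal H_i$, let $\hat H=H_i\otimes1+1\otimes H_i$, and let $S$ be the exchange that implements $\mathsf s_0$. The operators $S\hat HS$ and $\hat H+Y$ implement the same dynamics in an irreducible representation, so they differ by a constant. Conjugating by $S$ once more shows that this constant is zero. Thus $\hat H+Y$ has kernel $\mathbb C\Theta_{i,0}$ and no other spectrum below $\gamma$.

The overlap $\kappa_i=\langle\Theta_{i,0},\Psi_i\rangle$ is the trace of the square of the half-chain density operator of $\Omega_i$. In particular, $\kappa_i>0$.

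The unitary $u_t=e^{it(\hat H+Y)}e^{-it\hat H}$ solves $\dot u_t=iu_t\,(\alpha_t\otimes\alpha_t)(Y)$ with $u_0=1$. It is therefore an element of $\mathfrak B$ that does not depend on the phase. By (F1) and Duhamel's formula, $t_r(u_t)\le Ce^{v|t|-r}$. Eq. (12) gives
$$\langle u\rangle_r\Psi_i\approx e^{-r(\hat H+Y)^2/2}\Psi_i\approx\kappa_i\Theta_{i,0},\qquad\langle u\rangle_r^*\Theta_{i,0}\approx e^{-r\hat H^2/2}\Theta_{i,0}\approx\kappa_i\Psi_i.$$
So the uniformly bounded operators $U_r=\langle u\rangle_r\sum_j\kappa_j^{-1}(Q_{j,r}\otimes1)\in\mathfrak B_r$ satisfy
$$U_r\Psi_i\approx\Theta_{i,0},\qquad U_r^*\Theta_{i,0}\approx\Psi_i\qquad\text{for all }i.\tag{13}$$

**Step 3. Local projectors.** Let $y=2r+1$ and
$$T=(\tau_yU_r)^*\,S_{(-y,y]}\,\tau_{-y}U_r\in\mathfrak B_{3r+1}.$$
By Eq. (13) and translation, $T\Psi_i\approx\Psi_i$. For $A\in\mathfrak A_r$ we have exactly $(A\otimes1)T=T(1\otimes A)$, and hence
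$$\|A\,(\mathrm{id}\otimes\omega_i)(T)\|\le\|T\|\,\|A\Omega_i\|.$$
The operators $\Pi_r=\sum_i(\mathrm{id}\otimes\omega_i)(T)\,Q_{i,r}$ are therefore local projectors for $\Omega$.

So far we have used only that the $\omega_i$ are distinct gapped ground states permuted by $\tau$. The states $\omega_i\otimes\omega_i$ of the doubled chain have the same properties. So $\bigoplus_i\Psi_i$ admits local projectors in $\mathfrak B$. Their images under $\mathsf s_0$ are local projectors for $\bigoplus_i\Theta_{i,0}$.

**Step 4. Proof of (a) and (b).** Lemma 5 applied to $F_r$ gives a self-adjoint $F\in\mathcal E$ with $F\Omega_j=\mu_j\Omega_j$. Take $M_i=f_i(F)$.

Lemma 5 applied to $U_r$ gives a localized $U$ with $U\Psi_i=\Theta_{i,0}$ and $U^*\Theta_{i,0}=\Psi_i$. The localized operator $V=2U(1+U^*U)^{-1}$ satisfies the same identities. It is a contraction because $4t\le(1+t)^2$.

**Step 5. Proof of (c).** Let $\bar h=N^{-1}\sum_{z=0}^{N-1}\tau_zh$. Then $\bar h\sim h$, and $\omega_j(\bar h)=e_*$ for every $j$ by Assumption 1(a). The energy current
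$$J=i\sum_{x<0\le y}[\tau_x\bar h,\tau_y\bar h]$$
is local and self-adjoint, and $i[H,\bar h]=J-\tau J$. With $\beta(t)=\int_0^t\alpha_s(J)\,ds$, we obtain
$$\alpha_t\bar h=\bar h+\beta(t)-\tau\beta(t).\tag{14}$$

By Eq. (12), $\langle\beta\rangle_r\Omega_j\approx\zeta_r(H_j)J\Omega_j$, where $\zeta_r(E)=(e^{-rE^2/2}-1)/(iE)$ and $\zeta_r(0)=0$. By the gap, these vectors converge exponentially fast. Lemma 5 gives a self-adjoint $b\in\mathcal E$ with $\langle\beta\rangle_r\Omega\to b\Omega$. Since $\|(\tau A)\Omega\|=\|A\Omega\|$ for all $A$, also $(\tau\langle\beta\rangle_r)\Omega\to(\tau b)\Omega$.

Integrate Eq. (14) against $\nu_r$, apply the result to $\Omega$, and let $r\to\infty$. This gives $e_*\Omega=(\bar h+b-\tau b)\Omega$. Hence $k^h=\bar h-e_*+b-\tau b$ lies in $\mathcal J$ and satisfies $k^h\sim h-e_*$. ∎
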